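\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\RH}{RH}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Type II singularities with positive curvature]{Ricci flows with positive sectional curvature can form Type II singularities}
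\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 6$ with $n\not\equiv 0,1 \pmod 8$ we construct Ricci flows on $S^n$ which have positive sectional curvature at all times, shrink to a point, and form a Type II singularity. Given $q<2$, the flow can be chosen so that its curvature is not $O((T-t)^{-q})$.
\end{abstract}

\maketitle

\section{Introduction}

Let $g(t)$, $t\in[0,T)$, be a maximal solution of the Ricci flow
$$
\partial_t g=-2\Ric(g)
$$
on a closed manifold, with $T<\infty$. Following Hamilton \cite{Ham95}, the singularity at time $T$ is of \emph{Type I} if $(T-t)\max|\Rm|$ stays bounded, and of \emph{Type II} otherwise. Type I singularities are modelled on shrinking solitons \cite{EMT11}.

The sphere theorems obtained from the flow rest on two facts about a curvature condition: it is preserved, and the flows which satisfy it converge after rescaling \cite{Ham82,Ham86,BW08,BS09}. For positive sectional curvature, written $\sec>0$, the first fact fails. This was shown in dimensions $4$, $6$, $12$ and $24$ in \cite{BeK23,BW07,CW15}, and in dimensions $7$ and $13$ by Gonz\'alez-\'Alvaro and Zarei \cite{GZ25}.

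These results leave open what happens to a flow which does keep $\sec>0$. There are many such flows outside the scope of the sphere theorems. For instance, every positively curved homogeneous metric on a compact rank one symmetric space stays positively curved \cite{DGZ26}. A homogeneous flow may collapse a fibration, but its singularity is always of Type I \cite{Bo15}. To our knowledge, none of the known Type II singularities on closed manifolds, such as those in \cite{GuZ08,AIK15,St19}, has $\sec\geq0$. One might therefore hope that the loss of positivity is the only obstacle, and that a flow which stays positively curved and shrinks to a point converges to a soliton. We show that this is false.

\begin{theo}\label{THM:A}
Let $n\geq6$ with $n\not\equiv0,1\pmod 8$, and let $q<2$. There is a Ricci flow $g(t)$, $t\in[0,T)$, on $S^n$ such that:
\begin{enumerate}
\item $g(t)$ has $\sec>0$ for all $t\in[0,T)$;
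\item $\diam g(t)\to0$ and $(\diam g(t))^2\max|\Rm(g(t))|\to\infty$ as $t\to T$;
\item $\limsup_{t\to T}\,(T-t)^q\max|\Rm(g(t))|=\infty$.
\end{enumerate}
\end{theo}

For $q\geq1$ the singularity is of Type II. By (2), no sequence of rescalings of the metrics $g(t)$ with $t\to T$ converges smoothly to a metric on $S^n$, even modulo diffeomorphisms.

The proof works whenever $n=m+k$ with $2\leq m<\RH(k)$, where $\RH(k)$ is the Radon--Hurwitz number. This also covers $n=24$, and hence all the dimensions $6,7,12,13,24$ of the homogeneous examples above. For non-negative curvature the congruence condition can be dropped.

\begin{theo}\label{THM:B}
For every $n\geq6$ and $q<2$ there is a Ricci flow on a closed simply connected $n$-manifold which has $\sec\geq0$ at all times and satisfies conclusion \textup{(3)} of Theorem~\ref{THM:A}.
\end{theo}

Let us describe the idea. Write $s=T-t$. In a degenerate neckpinch, as constructed by Angenent and Vel\'azquez \cite{AV97} for mean curvature flow and by Angenent, Isenberg and Knopf \cite{AIK15} for Ricci flow, the solution is close to a shrinking cylinder. On $\R^k\times S^m$, the corresponding squared radius of the spheres is about $2(m-1)(s-\varepsilon P)$, where $P$ is a polynomial solution of the heat equation. We take $P=|x|^d$ at the final time. The planes spanned by a vector in $\R^k$ and a vector tangent to $S^m$ then have curvature about $\varepsilon\nabla^2P/2s$. This is positive for $|x|\gg\sqrt s$. However, $\nabla^2P$ has Gaussian average zero, so there is negative curvature of size $\varepsilon s^{d/2-2}$ near the centre.

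To remove it, we twist the cylinder by a connection which is fat in the sense of Weinstein \cite{We80}. Such connections are a classical source of positive curvature on bundles with small fibres \cite{CDR92,Ta03}. Globally they are very rare, but we only need one over a small ball, and there a Clifford module suffices. The twist disappears in the blow-up limit, yet it adds a positive term of size $s$ to the curvature of the mixed planes. For $d\geq6$ and small $\varepsilon$ this outweighs the negative term.

The second ingredient is that the curvature operator becomes positive at a distance from the centre where the flow is still almost cylindrical. The maximum principle then keeps it positive on the rest of the manifold. Thus we never have to analyze the caps, where the curvature is largest. Finally, the diameter tends to zero much more slowly than $\sqrt s$, which forces the fast blow-up.

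The passage from an approximate to an exact solution uses a finite-dimensional shooting argument, as in \cite{BK94,AV97,AIK15,St19}. We localize it by means of pseudolocality \cite{Pe02,Lu10} and Kotschwar's energy method \cite{Ko14}. A general mode analysis of Ricci flows near cylinders, which we do not use, has been developed by Bamler and Lai \cite{BL26}.

Section~\ref{S:metrics} contains the curvature formulas for the twisted metrics. In Section~\ref{S:approx} we build the approximate solution and determine the sign of its curvature. In Section~\ref{S:exact} we produce an exact flow on $S^n$ which follows it. The theorems are proved in Section~\ref{S:proofs}.

\section{Warped connection metrics}\label{S:metrics}

In this section we describe the metrics used near the centre of the singularity. Throughout the paper $2\leq m<\RH(k)$ and $n=m+k$. Recall that $\RH(k)=8a+2^b$ if $k$ is an odd multiple of $2^{4a+b}$ with $0\leq b\leq3$.

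\subsection{Curvature}
On an open set $\Omega\subset\R^k$ take a metric $\check g$, a positive function $u$, and an $\mathfrak{so}_{m+1}$-valued one-form $A$ with curvature $F=dA+A\wedge A$. Let $\theta$ be the position vector of the unit sphere $S^m\subset\R^{m+1}$. On $\Omega\times S^m$ consider
\begin{equation}\label{EQ:metric}
g=\check g+u^2|d\theta+A\theta|^2 .
\end{equation}
The projection to $(\Omega,\check g)$ is a Riemannian submersion. We write $X,Y,Z,Z'$ for horizontal unit vectors, identified with their projections, and $v,w,w'$ for vertical unit vectors. Then $\bar v=uv$ is a Euclidean unit vector. The O'Neill tensors are
$$
\mathsf A_XY=-\tfrac12F(X,Y)\theta,\qquad \mathsf T_vw=-g(v,w)\nabla\log u .
$$
Derivatives of $u$ are taken on $(\Omega,\check g)$. Let $D$ be the covariant derivative defined by $A$ and $\check g$, and let $e_i$ be a $\check g$-orthonormal basis. Our sign convention is that $\Rm(X,v,X,v)$ is a sectional curvature.

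\begin{lemma}\label{LEM:ONeill}
On vertical vectors, $\Rm$ is the tensor of constant curvature $(1-|\nabla u|^2)/u^2$, and
\begin{equation}\label{EQ:mixed}
\Rm(X,v,X,v)=-\frac{\nabla^2u(X,X)}{u}+\frac{u^2}4\sum_i\langle F(X,e_i)\theta,\bar v\rangle^2 .
\end{equation}
If $u\leq1$, then, with $C$ depending only on $n$ and a bound for $|F|$,
\begin{gather*}
|(\Rm-\Rm_{\check g})(X,Y,Z,Z')|\leq Cu^2,\\
|\Rm(X,v,Y,w)+u^{-1}\nabla^2u(X,Y)g(v,w)|\leq C,\qquad |\Rm(X,Y,v,w)|\leq C,\\
|\Rm(X,Y,Z,v)|\leq C(u|DF|+|\nabla u|),\qquad |\Rm(X,v,w,w')|\leq C|\nabla u| .
\end{gather*}
\end{lemma}

\begin{proof}
Insert $\mathsf A$ and $\mathsf T$ into O'Neill's equations \cite[9.28]{Be87}. We have $|\mathsf A|\leq Cu$, and the derivative of the Killing field $F(X,Y)\theta$ in a fibre has norm at most $C$. The normal derivative of $\nabla\log u$ in the direction $v$ is $\mathsf A_{\nabla\log u}v$, which has norm at most $C|\nabla u|$. The bound for $\Rm(X,Y,v,w)$ follows from the preceding one by the Bianchi identity, in which the Hessian terms cancel.
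\end{proof}

\subsection{The Ricci flow equation}
Put $\dv F=\sum_i(D_{e_i}F)(e_i,\cdot)$ and
$$
\Phi(X,Y)=\sum_i\langle F(X,e_i)\theta,F(Y,e_i)\theta\rangle,\qquad
\Psi(v)=\sum_{i,j}\langle F(e_i,e_j)\theta,\bar v\rangle^2 .
$$
By \cite[9.36]{Be87},
\begin{align*}
\Ric(X,Y)&=\big(\Ric_{\check g}-mu^{-1}\nabla^2u-\tfrac12u^2\Phi\big)(X,Y),\\
\Ric(v,v)&=(m-1)u^{-2}(1-|\nabla u|^2)-u^{-1}\Delta_{\check g}u+\tfrac14u^2\Psi(v),\\
\Ric(X,v)&=-\tfrac12\big\langle\big(u\dv F(X)+(m+2)F(\nabla u,X)\big)\theta,\bar v\big\rangle .
\end{align*}
Now let $\check g$, $u$ and $A$ depend on time. Put $U=u^2$, and let $V$ be the horizontal lift of $-m\nabla\log u$. The horizontal, vertical and mixed parts of $\cL_Vg$ are $-2m\nabla^2\log u$, $-2m|\nabla\log u|^2g$ and $-m\langle F(\nabla u,X)\theta,\bar v\rangle$. Hence $\cR=\partial_tg+2\Ric-\cL_Vg$ is given by
\begin{equation}\label{EQ:defect}
\begin{aligned}
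\cR(X,Y)&=\big(\partial_t\check g+2\Ric_{\check g}-U\Phi-\tfrac m2U^{-2}dU\otimes dU\big)(X,Y),\\
\cR(v,v)&=U^{-1}\big(\partial_tU-\Delta_{\check g}U+2(m-1)\big)+U^{-2}|dU|^2+\tfrac12U\Psi(v),\\
\cR(X,v)&=u\langle(\partial_tA-\dv F)(X)\theta,\bar v\rangle-2\langle F(\nabla u,X)\theta,\bar v\rangle .
\end{aligned}
\end{equation}

\subsection{A fat curvature form}
Since $m<\RH(k)$, the space $\R^k$ is an orthogonal module over the Clifford algebra $\mathrm{Cl}_m\cong\mathrm{Cl}^0_{m+1}$, see \cite[Chapter~I]{LM89}. This gives a linear map $J\colon\Lambda^2\R^{m+1}\to\mathfrak{so}_k$ such that $J(\theta\wedge\bar v)$ is an orthogonal complex structure whenever $\theta,\bar v$ are orthonormal. Define a constant $\mathfrak{so}_{m+1}$-valued two-form $F_0$ on $\R^k$ by
$$
\langle F_0(X,Y)\theta,\bar v\rangle=2\langle J(\theta\wedge\bar v)X,Y\rangle .
$$
This is the algebraic model for the curvature of the even Clifford structures of \cite{MS11}. With respect to the Euclidean metric,
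\begin{equation}\label{EQ:fat}
\sum_i\langle F_0(X,e_i)\theta,\bar v\rangle^2=4 .
\end{equation}
In particular, $F_0$ has $\Phi=4m\langle\cdot,\cdot\rangle$ and $\Psi=4k$. This is the only place where the Radon--Hurwitz condition is needed.

\section{An approximate solution}\label{S:approx}

Here we construct a positively curved family of metrics which solves the Ricci flow, modulo diffeomorphisms, up to a small error.

\subsection{The shrinking cylinder}
From now on the singular time is $t=0$. For $t<0$ and $x\in\R^k$ put
$$
s=-t,\quad \tau=-\log s,\quad y=x/\sqrt s,\quad \langle y\rangle=(1+|y|^2)^{1/2},\quad \rho=(|x|^2+s)^{1/2}.
$$
Let $g_c(t)=|dx|^2+2(m-1)s|d\theta|^2$ be the shrinking cylinder, $\Delta_L$ its Lichnerowicz Laplacian, and $B(R)=\{|x|<R\}\times S^m$.

By rescaling vertical vectors, we identify the tangent bundle with the metric $g_c(t)$ isometrically with a fixed Euclidean bundle. A symmetric $2$-tensor $f$ then becomes a function of $(y,\tau)$ with values in the sections of a fixed bundle over $S^m$. In these terms
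\begin{equation}\label{EQ:L}
s(\partial_tf-\Delta_Lf)=(\partial_\tau-L)f,\qquad L=\Delta_y-\tfrac12y\cdot\nabla_y+\Delta_S+2\mathring R .
\end{equation}
Here $\Delta_S$ and $\mathring R$ are the rough Laplacian and the curvature action of the sphere of radius $\sqrt{2(m-1)}$. If $f^v$ is the vertical block of $f$, then
\begin{equation}\label{EQ:top}
2\langle\mathring Rf,f\rangle=\frac{(\tr f^v)^2-|f^v|^2}{m-1}\leq|f|^2 .
\end{equation}
All $C^i$ norms on the cylinder are taken in the variables $(y,\theta)$, so they are scale invariant.

Fix an even integer $d\geq6$ and exponents
$$
\frac1d<\gamma_0<\gamma<\frac1{d-1}<\gamma_1<\frac1{d-2}.
$$
We work in the region $\cD=\{|x|\leq s^{\gamma_0}\}$, with $s$ small. There both $\rho$ and $\rho^d/s$ are bounded by a positive power of $s$. For a tensor $f$, the notation $f=O(\omega)$ means that $f$ and each of its iterated derivatives by $\sqrt s\,\partial_{x_i}$, by $s\partial_t$ and along $S^m$ is bounded on $\cD$ by a constant times $\omega$. We also fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$.

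\subsection{The model metric}
Let $g_S$ be the metric of the unit $k$-sphere in normal coordinates, and put
$$
P=\sum_{i\geq0}\frac{t^i}{i!}\Delta_{\R^k}^i|x|^d .
$$
Then $\partial_tP=\Delta_{\R^k}P$, and $P$ is homogeneous of degree $d$ in $(x,\sqrt s)$. Let $A_0=\frac12F_0(x,\cdot)$, and let $A_1$ be the one-form $\dv F$ computed from $A_0$ and $g_S$. We define $g_0(t)$ to be the metric \eqref{EQ:metric} with
\begin{equation}\label{EQ:ansatz}
\begin{gathered}
\check g=\big(1+2(k-1)s-4m(m-1)s^2\big)g_S,\qquad A=A_0-sA_1,\\
U=2(m-1)sN,\qquad N=1-\varepsilon P/s+\tfrac43k(m-1)s^2 .
\end{gathered}
\end{equation}
The constant $\varepsilon>0$ is chosen in the next proposition. Note that $N\to1$ on $\cD$. The tensors $F$ and $DF$ are smooth in $(x,s)$. Since the curvature of $A_0$ is $F_0+A_0\wedge A_0$, we have $F=F_0$ and $DF=0$ at $(x,s)=(0,0)$. Put
$$
\lambda=s^2+\rho^{d-2},\qquad \mu=\min\{s,\lambda\}.
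$$

\begin{proposition}\label{PROP:curvature}
There are $\varepsilon,c_0,C_0>0$ such that the following holds for small $s$. Let $f$ be a symmetric $2$-tensor whose $C^2$ norm at a point of $\cD$ is at most $c_0\mu$. Then, at that point:
\begin{enumerate}
\item $g_0+f$ has $\sec>0$;
\item if $\rho^{d-2}\geq C_0s$, then $g_0+f$ has positive curvature operator.
\end{enumerate}
Part \textup{(2)} remains true if $A$ is replaced by $\chi(|x|/R)A$, for any $R\geq\sqrt s$.
\end{proposition}

\begin{proof}
The tensor $s\Rm(g_0)$ is bounded, and adding $f$ changes it by at most $Cc_0\mu$. So it suffices to bound the sectional curvatures of $g_0$, respectively its curvature operator, from below by $c\mu/s$ for some $c>0$.

We begin with the mixed planes. At $s=0$ the Euclidean Hessian of $P$ is at least $6|x|^{d-2}$. By homogeneity it is everywhere at least $5\rho^{d-2}-Cs^{(d-2)/2}$. Since $d\geq6$, there is $C_1=C_1(k,d)$ such that the Hessian with respect to $\check g$ satisfies $\nabla^2P\geq(4\rho^{d-2}-C_1s^2)\check g$ on $\cD$. We set $\varepsilon=1/(2C_1)$. Then
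\begin{equation}\label{EQ:hessian}
-s\frac{\nabla^2u}u\geq-s\frac{\nabla^2U}{2U}=\frac{\varepsilon\nabla^2P}{2N}\geq\big(\varepsilon\rho^{d-2}-\tfrac12s^2\big)\check g .
\end{equation}
By \eqref{EQ:fat}, the last term in \eqref{EQ:mixed} equals $2(m-1)s(1+o(1))$. Therefore
\begin{equation}\label{EQ:mixedpositive}
s\Rm(X,v,X,v)\geq\varepsilon\rho^{d-2}+s^2\geq c\lambda .
\end{equation}

Next, $|\nabla u|\leq C\rho^{d-1}/\sqrt s=o(1)$ and $|DF|\leq C\rho$. By Lemma~\ref{LEM:ONeill}, the form $s\Rm$ is at least $cs$ on horizontal bivectors and at least $c$ on vertical bivectors. Its components with exactly one or exactly three vertical entries are bounded by
\begin{equation}\label{EQ:odd}
C\big(s^{3/2}\rho+s^{1/2}\rho^{d-1}\big)=o\big(\sqrt{s\lambda}\big).
\end{equation}

To prove (1), take a $2$-plane and diagonalize the horizontal part of the metric on it. This gives an orthonormal basis $X+v$, $Y+w$ with $X\perp Y$ and $v\perp w$, where these four vectors need not have unit length. Put
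$$
a=|X||Y|,\qquad b=|v||w|,\qquad e^2=|X|^2|w|^2+|Y|^2|v|^2,
$$
so that $a^2+b^2+e^2=1$. We expand the curvature on the bivector $X\wedge Y+v\wedge w+X\wedge w+v\wedge Y$. Since $v\perp w$, the Hessian of $u$ does not contribute to $\Rm(X,w,v,Y)$. So this term and $\Rm(X,Y,v,w)$ are both bounded by $Cab$. Together with \eqref{EQ:mixedpositive} and \eqref{EQ:odd} we obtain
$$
s\cdot\sec\geq c(sa^2+b^2+\lambda e^2)-Csab-o\big(\sqrt{s\lambda}\big)(a+b)e .
$$
For small $s$ the last two terms are absorbed by half of the first one. Thus $s\cdot\sec\geq c\mu/2$.

To prove (2), split a bivector $\sigma$ into its horizontal, vertical and mixed parts, and let $a,b,e$ be their norms. Lemma~\ref{LEM:ONeill} and \eqref{EQ:hessian} give
$$
s\Rm(\sigma,\sigma)\geq c(sa^2+b^2)+(\varepsilon\rho^{d-2}-Cs)e^2-Csab-o\big(\sqrt{s\lambda}\big)(a+b)e .
$$
If $C_0$ is large, the coefficient of $e^2$ is at least $c\lambda$, and we conclude as before. This argument did not use \eqref{EQ:fat}. The connection $\chi(|x|/R)A$ satisfies $|F|\leq C$ and $|DF|\leq C/\rho$, because $|A|\leq C\rho$. It adds to \eqref{EQ:odd} a term $Cs^{3/2}/\rho\leq Cs^{1/2}\rho^{d-3}$, which is again $o(\sqrt{s\lambda})$.
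\end{proof}

\subsection{Improving the approximation}
Let $V$ and $\cR$ be as in \eqref{EQ:defect} for the family $g_0$. Let $W(g)^l=g^{ij}(\Gamma(g)-\Gamma(g_0))_{ij}^l$ be the DeTurck vector field, and put
$$
\cE(g)=-2\Ric(g)+\cL_{V+W(g)}g .
$$
Thus $\cR=\partial_tg_0-\cE(g_0)$. In the variables $(y,\theta)$, the tensor $s\cE(g)$ is a fixed smooth function of the $2$-jets of $g$ and $g_0$ and of the $1$-jet of $\sqrt s\,V$. Its derivative with respect to $g$, at $g=g_0=g_c$ and $V=0$, is $s\Delta_L$. Moreover, $g_0-g_c$ and $\sqrt s\,V$ are $O(\rho^2+\rho^d/s)$.

We call a tensor \emph{negligible} if it is $O(\tau^i\rho^{2d-2}/s)$ for some $i$.

\begin{proposition}\label{PROP:approx}
There is a symmetric $2$-tensor $h=O(\tau^i(s^2\rho+\rho^d))$, for some $i$, such that $g_1=g_0+h$ has $s(\partial_tg_1-\cE(g_1))$ negligible. In particular $|h|_{C^2}=o(\mu)$ on $\cD$.
\end{proposition}

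\begin{proof}
For an integer $l\geq0$, let $\cP_l$ be the span of the tensors $\tau^ix^\alpha s^{b/2}\psi(\theta)$, where $i,b\geq0$ are integers, $|\alpha|+b=l$, and $\psi$ is smooth. These are the products of $e^{-l\tau/2}$ with polynomials in $(\tau,y)$ of degree at most $l$ in $y$. Put
$$
\cJ_l=s^2\cP_{l-4}\quad\text{for }5\leq l<d,\qquad \cJ_l=\cP_l\quad\text{for }l\geq d,
$$
and let $\cJ_{\geq l}$ be the sum of the $\cJ_{l'}$ with $l'\geq l$. These spaces are closed under differentiation in $(y,\theta)$, and the following rules are immediate.
\begin{itemize}
\item $\cP_{l'}\cdot\cJ_l\subset\cJ_{l+l'}$.
\item $(s^{-1}\cP_d)\cdot\cJ_l$ lies in $\cJ_{l+d-2}$ if $l<d$, and is negligible if $l\geq d$.
\item $\cJ_l$ is negligible if $l\geq2d-4$.
\end{itemize}
Call a \emph{small coefficient} a smooth function of $\theta$ and of finitely many elements of $\cP_1,\cP_2,\dots$ and $s^{-1}\cP_d$ which vanishes when these elements vanish. All such elements are $O(s^\delta)$ for some $\delta>0$. Expanding by Taylor's formula to high order and using the rules, we see that multiplication by a small coefficient maps $\cJ_l$ into $\cJ_{\geq l+1}$, modulo negligible terms. In the same way, $s^2$ times a small coefficient lies in $\cJ_{\geq5}$, modulo negligible terms.

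We first claim that $s\cR\in\cJ_{\geq5}$, modulo negligible terms. The terms of $s\cR$ which are quadratic in $dU$ are negligible. Dropping them, \eqref{EQ:defect} and \eqref{EQ:ansatz} give
\begin{align*}
s\cR(X,Y)&\equiv2(m-1)s^2(4mg_S-N\Phi)(X,Y),\\
s\cR(v,v)&\equiv(m-1)s^2\big(N\Psi(v)-4k/N\big)+\varepsilon N^{-1}(\Delta_{\check g}-\Delta_{\R^k})P .
\end{align*}
By \eqref{EQ:fat}, the factors multiplying $s^2$ are small coefficients. The Taylor series of $(\Delta_{\check g}-\Delta_{\R^k})P$ in $(x,\sqrt s)$ starts in degree $d$. In $s\cR(X,v)$, the form $\partial_tA-\dv F$ vanishes at $s=0$, so the first term is $s^{5/2}$ times a smooth function of $(x,s,\theta,N)$. The second term is such a function contracted with $\sqrt s\,dP\in\cP_d$. Finally, the frames adapted to $g_0$ and to $g_c$ differ by small coefficients. This proves the claim.

Next we claim that $\partial_\tau-L$ maps $\cJ_l$ onto itself. Expand in the Hermite polynomials, which are the eigenfunctions of $\Delta_y-\frac12y\cdot\nabla_y$. It then suffices to solve $(\partial_\tau-K)f=\tau^i\psi$ by a polynomial in $\tau$, where $K=\Delta_S+2\mathring R+\mathrm{const}$ is self-adjoint and elliptic on $S^m$. If $\psi\in\ker K$, we integrate in $\tau$. If $\psi\perp\ker K$, we take $f=-\sum_{a\geq0}K^{-a-1}\partial_\tau^a(\tau^i\psi)$.

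Now suppose that $h\in\cJ_{\geq5}$, and that $s(\partial_t-\cE)(g_0+h)$ lies in $\cJ_{\geq l}$ modulo negligible terms. This holds for $h=0$ and $l=5$. Adding $f\in\cJ_l$ to $h$ changes this expression by $(\partial_\tau-L)f$, plus contractions of $f,\nabla f,\nabla^2f$ with small coefficients. Indeed, the jets of $g_0-g_c$, $\sqrt s\,V$, $h$ and $f$ are small coefficients, and the linearization at the cylinder is \eqref{EQ:L}. By the second claim we can choose $f$ to cancel the part in $\cJ_l$, which raises $l$ by one. We stop at $l=2d-4$.
\end{proof}

\section{From the approximate solution to a flow on the sphere}\label{S:exact}

We first prove a linear estimate and a locality lemma. Then we close up $g_1$ to a finite-dimensional family of metrics on $S^n$, and show that the flow of one of them stays near $g_1$ until time $0$.

\subsection{The linearized flow}
The operator $L$ is self-adjoint for the measure $e^{-|y|^2/4}dy\,d\theta$. It has an eigenbasis consisting of products of a Hermite polynomial $H_\alpha(y)$ with an eigensection of $\Delta_S+2\mathring R$. By \eqref{EQ:top}, such a product has eigenvalue at most $1-|\alpha|/2$. Only finitely many eigenvalues, counted with multiplicity, lie above any given number. Choose
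$$
0<\beta<\min\{\tfrac16,\ (2d-2)\gamma_1-2,\ d\gamma_1-1\},\qquad \nu=d-2-\beta,
$$
such that $-\nu$ is not an eigenvalue. The size of the error that we allow is
$$
\omega=e^{-\nu\tau}\langle y\rangle^{2d-2}=s^{-1-\beta}\rho^{2d-2}.
$$
Negligible tensors are $O(s^{\beta/2}\omega)$, and the choice of $\beta$ gives
\begin{equation}\label{EQ:omega}
\omega=o(\sqrt s)\ \text{ on }\cD,\qquad \omega=o(\mu)\ \text{ on }\{|x|\leq Cs^{\gamma_1}\}\text{ for each fixed }C.
\end{equation}

Let $\|f\|$ be the supremum over $(y,\theta)$ of $\langle y\rangle^{2-2d}$ times the $C^{2,1/2}$ norm of $f$ on the unit ball about $(y,\theta)$. Let $\cU$ be the finite-dimensional sum of the eigenspaces with eigenvalue greater than $-\nu$, with its $L^2$ norm $|\cdot|$. The orthogonal projection $\pi$ onto $\cU$ is bounded for $\|\cdot\|$. The elements of $\cU$ have degree less than $2d-2$ in $y$. Hence
\begin{equation}\label{EQ:tail}
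\|z-\chi(|y|/Y)z\|\leq o(1)|z|\qquad\text{for }z\in\cU,\text{ as }Y\to\infty .
\end{equation}

\begin{lemma}\label{LEM:linear}
If $\Lambda$ is large, then $\cA=e^{\Lambda(L+\nu)}$ satisfies $|\cA z|\geq2|z|$ for $z\in\cU$, and $\|\cA f\|\leq\frac14\|f\|$ whenever $\pi f=0$.
\end{lemma}

\begin{proof}
The first assertion is clear. For the second, choose $\nu'\in(\nu,d-2)$ such that $L$ has no eigenvalue in $[-\nu',-\nu]$. Let $\|f\|\leq1$ and $\pi f=0$, and put $f(\tau)=e^{\tau L}f$. On bounded time intervals $\|f(\tau)\|$ is bounded, by Schauder theory in the variables $(x,t)$. The $L^2$ norm of $f(\tau)$ is at most $Ce^{-\nu'\tau}$. By local parabolic estimates, $|f(\tau)|\leq C(Y)e^{-\nu'\tau}$ pointwise on $\{|y|\leq Y\}$.

By \eqref{EQ:top}, the pointwise norm of $f(\tau)$ is a subsolution of $\partial_\tau-\Delta_y-\Delta_S+\frac12y\cdot\nabla_y-1$. With $p=2d-2$, this operator multiplies $e^{-\nu'\tau}|y|^p$ by
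$$
d-2-\nu'-p(p+k-2)|y|^{-2},
$$
which is positive for $|y|\geq Y$ if $Y$ is large. The maximum principle for solutions of polynomial growth gives $|f(\tau)|\leq Ce^{-\nu'\tau}\langle y\rangle^p$ everywhere. Interior Schauder estimates in the variables $(x,t)$ improve this to $\|f(\tau)\|\leq Ce^{-\nu'\tau}$. Since $\nu'>\nu$, the lemma follows.
\end{proof}

\subsection{Flows which agree on a large ball}
The next lemma lets us ignore the part of the manifold which is far from the centre.

\begin{lemma}\label{LEM:local}
Given $n$ and positive constants $\kappa,K,K_0,K_1,\dots$, there are positive constants $\ell_0,c,C_0',C_1',\dots$ with the following property. Let $g(t)$, $t\in[0,T']$, $T'\leq1$, be a Ricci flow on a closed $n$-manifold. Let $\Omega$ be the $g(0)$-ball of radius $\ell\geq\ell_0$ about $p$, and let $\hat g(t)$, $t\in[0,T']$, be a Ricci flow on $\Omega$ with $\hat g(0)=g(0)$. Suppose that on $\Omega$
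$$
|\Rm(\hat g(t))|\leq K,\qquad |\nabla^i\Rm(g(0))|\leq K_i\quad\text{for all }i,
$$
and that $g(0)$-balls of radius $r\leq1$ centred in $\Omega$ have volume at least $\kappa r^n$. Then $|\hat\nabla^i(g-\hat g)|(p,t)\leq C_i'e^{-c\ell}$ for all $i$ and $t$.
\end{lemma}

\begin{proof}
Balls $B(p',r)$ in this proof refer to $g(0)$. Suppose first that $|\Rm(g)|\leq K'$ on $B(p',\ell')\times[0,t']$, where the ball lies in $\Omega$ and $\ell'$ is large. We claim that
\begin{equation}\label{EQ:close}
|\hat\nabla^i(g-\hat g)|(p',t)\leq C(i,K')e^{-\ell'/4}\qquad\text{for }t\leq t' .
\end{equation}
By Shi's local estimates with initial derivative bounds \cite[Theorem~3.29]{MT07}, all derivatives of both curvature tensors are bounded on $B(p',\ell'-1)\times[0,t']$. So the metrics are uniformly equivalent there, and all derivatives of $H=g-\hat g$ are bounded. Let $G$ and $S$ be the differences of the connections and of the curvature tensors. By \cite[Section~1]{Ko14},
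\begin{gather*}
|\partial_tH|\leq C|S|,\qquad|\partial_tG|\leq C(|H|+|G|+|\nabla S|),\\
|\partial_tS-\Delta S-\dv Q|\leq C(|H|+|G|+|S|),
\end{gather*}
for a tensor $Q$ with $|Q|\leq C(|H|+|G|)$. Put $e=|H|^2+|G|^2+|S|^2$, and let $\eta$ be the positive part of $\exp(-b\operatorname{dist}_{g(0)}(p',\cdot))-\exp(-b(\ell'-1))$. Integrating by parts and absorbing the terms with $\nabla S$, we get
$$
\frac d{dt}\int\eta^2e\leq C\int(\eta^2+|\nabla\eta|^2)e\leq C_b\int\eta^2e+C_b\exp(-2b\ell')\vol B(p',\ell'-1).
$$
The volume grows at most exponentially in $\ell'$. For a fixed large $b$, Gronwall's inequality therefore gives $\int_{B(p',1)}|H|^2\leq C\exp(-\ell')$. Interpolation with the higher derivative bounds yields \eqref{EQ:close}.

It remains to obtain the curvature bound. We use Lu's form of pseudolocality \cite{Lu10}. It states that if a closed Ricci flow has, at one time, $|\Rm|\leq r_0^{-2}$ on a ball of radius $r_0$ and volume at least $v_0r_0^n$, then $|\Rm|\leq(\epsilon_0r_0)^{-2}$ at the centre for a further time $(\epsilon_0r_0)^2$, as long as the flow is defined. Here $\epsilon_0=\epsilon_0(n,v_0)$. Hence there are $\delta,K'>0$, depending only on $n,\kappa,K$, with the following property: if $g(t')$ is $\delta$-close to $\hat g(t')$ in $C^2$ on $B(p',1)\subset\Omega$, then $|\Rm(g)|\leq K'$ at $p'$ during $[t',t'+\delta]\cap[0,T']$.

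Let $M=\lceil1/\delta\rceil$ and $\ell'=\ell/(4M)$. Starting from $t'=0$, we apply this property and \eqref{EQ:close} alternately, always using \eqref{EQ:close} from time $0$. If $\ell$ is large, each round extends the time interval by $\delta$ and reduces the radius of the ball about $p$ by at most $\ell'+1$. After $M$ rounds we have \eqref{EQ:close} at $p$ for all times.
\end{proof}

\subsection{The initial metrics}
Fix $\Lambda\geq1$ as in Lemma~\ref{LEM:linear}, with $e^{\gamma\Lambda}\geq4$. For a small $s_0>0$ put
$$
s_j=e^{-j\Lambda}s_0,\quad t_j=-s_j,\quad\tau_j=-\log s_j,\quad R_j=s_j^\gamma,\quad r_j=s_j^{\gamma_1},\quad\chi_j=\chi(|x|/R_j).
$$
Thus $\sqrt{s_j}\ll r_j\ll R_j$. From now on, $o(1)$ denotes a quantity which tends to $0$ as $s_0\to0$, uniformly in $j$ and in the parameter $z$ below. Constants may depend on $\Lambda$.

For $z\in\cU$ with $|z|\leq2$, consider on $B(8R_0)$ the metric
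\begin{equation}\label{EQ:initial}
\check g+U|d\theta+\zeta A\theta|^2+\zeta h+e^{-\nu\tau_0}\chi(|x|/r_0)z,\qquad\zeta=\chi(|x|/2R_0),
\end{equation}
where all terms are evaluated at time $t_0$. By Propositions~\ref{PROP:curvature} and~\ref{PROP:approx} and by \eqref{EQ:omega}, it has positive curvature operator for $|x|\geq r_0$.

For $|x|\geq6R_0$, the metric is a doubly warped product $d\ell^2+b(\ell)^2g_{S^{k-1}}+u(\ell)^2g_{S^m}$. It satisfies
\begin{equation}\label{EQ:concave}
b''<0,\qquad u''<0,\qquad0<b'<1,\qquad-1<u'<0,
\end{equation}
by \eqref{EQ:ansatz} and \eqref{EQ:hessian}. The curvature operator of a doubly warped product has the eigenvalues
$$
-\frac{b''}b,\qquad-\frac{u''}u,\qquad\frac{1-b'^2}{b^2},\qquad\frac{1-u'^2}{u^2},\qquad-\frac{b'u'}{bu},
$$
so it is positive whenever \eqref{EQ:concave} holds.

Let $\ell_1$ correspond to $|x|=7R_0$, and choose $\ell_2$ with $u(\ell_1)<\ell_2-\ell_1<u(\ell_1)/|u'(\ell_1)|$. We continue $b$ and $u$ from $\ell_1$ to $\ell_2$ so that \eqref{EQ:concave} holds on $[\ell_1,\ell_2)$, while
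$$
u=\sin(\ell_2-\ell),\qquad b=b(\ell_2)-(\ell_2-\ell)^2\qquad\text{near }\ell_2 .
$$
For $b$, choose a positive function $-b''$ with the prescribed germs at both ends and with integral $b'(\ell_1)$. For $u$, the positive function $-u''$ must have the prescribed germs and satisfy
$$
\int_{\ell_1}^{\ell_2}(-u'')=1-|u'(\ell_1)|,\qquad\int_{\ell_1}^{\ell_2}(\ell_2-\ell)(-u'')=u(\ell_1)-|u'(\ell_1)|(\ell_2-\ell_1).
$$
This can be arranged, because the quotient of the second number by the first lies in $(0,\ell_2-\ell_1)$. The metric closes up smoothly at $\ell_2$, and the five eigenvalues have positive limits there.

We have obtained a metric on $(D^k\times S^m)\cup(S^{k-1}\times D^{m+1})=S^n$ which depends continuously on $z$. Let $g(t)$, $t\geq t_0$, be its maximal Ricci flow, and let $\varphi_0\colon B(4R_0)\to S^n$ be the inclusion.

\subsection{The inductive step}
Suppose that $g$ exists at time $t_j$. Given an embedding $\varphi_j\colon B(4R_j)\to S^n$, put
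$$
f_j=e^{\nu\tau_j}\chi_j\big(\varphi_j^*g(t_j)-g_1(t_j)\big),\qquad z_j=\pi f_j,
$$
where $f_j$ is regarded as a function of $y=x/\sqrt{s_j}$ and $\theta$. We will propagate the following properties.
\begin{itemize}
\item[(P1)] $\|f_j-z_j\|\leq1$.
\item[(P2)] $|\nabla^i\Rm(g(t_j))|\leq K_is_j^{-1-i/2}$ on the image of $\varphi_j$, for all $i$.
\item[(P3)] $g(t_j)$ has positive curvature operator outside $\varphi_j(B(r_j))$.
\end{itemize}
The constants $K_i$ are independent of $s_0$, $j$ and $z$. We take them so large that (P2) holds for $j=0$, and larger than the dimensional constants which arise in Step 2 below. By construction (P3) holds for $j=0$. By \eqref{EQ:tail} we have $\|f_0-z\|=o(1)$, so (P1) holds for $j=0$ and $|z_0-z|=o(1)$.

\begin{proposition}\label{PROP:step}
Let $s_0$ be small. Suppose that $\varphi_j$ satisfies \textup{(P1)--(P3)} and $|z_j|\leq1$. Then $g$ exists and has $\sec>0$ on $[t_j,t_{j+1}]$, and there is an embedding $\varphi_{j+1}$ which satisfies \textup{(P1)--(P3)} and
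\begin{equation}\label{EQ:recursion}
|z_{j+1}-\cA z_j|\leq\tfrac12 .
\end{equation}
If $\varphi_j$ depends continuously on $z$, then so do $\varphi_{j+1}$ and $z_{j+1}$.
\end{proposition}

\begin{proof}
\emph{Step 1: an auxiliary flow.} On the whole cylinder, for $t\in[t_j,t_{j+1}]$, consider the problem
\begin{equation}\label{EQ:aux}
\partial_tf=\Delta_Lf+\chi_j\big(\cE(g_1+f)-\partial_tg_1-\Delta_Lf\big),\qquad f(t_j)=e^{-\nu\tau_j}f_j .
\end{equation}
The support of $\chi_j$ lies in $\cD$ during this time. After parabolic rescaling by $s_j^{-1}$, the background is the fixed flow $g_c$ on $[-1,-e^{-\Lambda}]$. We use the parabolic H\"older spaces of orders $2+\frac12$ and $\frac12$ with the weight $e^{-\nu\tau_j}\langle x/\sqrt{s_j}\rangle^{2d-2}$, which is comparable to $\omega$. The Schauder estimates for $\partial_t-\Delta_L$ hold in these spaces, as one sees by conjugating with the weight. By (P1), the initial value has bounded norm.

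Consider the term multiplied by $\chi_j$ in \eqref{EQ:aux}. At $f=0$ it has norm $o(1)$, by Proposition~\ref{PROP:approx}. If $f$ ranges over a bounded set of the first space, then its unweighted norm on the support of $\chi_j$ is $o(1)$, by \eqref{EQ:omega}. The same is true of $g_0-g_c$, $h$ and $\sqrt s\,V$. Since $\Delta_L$ is the linearization at the cylinder, this term has Lipschitz constant $o(1)$ on bounded sets, as a map from the first space to the second.

The contraction principle now gives a solution of \eqref{EQ:aux} which differs by $o(1)$ in norm from the solution of the linear equation. In particular,
\begin{equation}\label{EQ:auxestimate}
|f|_{C^2}\leq C\omega,\qquad\|e^{\nu\tau_{j+1}}f(t_{j+1})-\cA f_j\|=o(1).
\end{equation}
The equation is uniformly parabolic and its data are smooth, so $f$ is smooth. By interior estimates, the $C^3$ norm of $f(t_{j+1})$ on $B(R_j)$ is bounded.

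\emph{Step 2: comparison with $g$.} On $B(2R_j)$, the metric $\tilde g=g_1+f$ solves $\partial_t\tilde g=\cE(\tilde g)$, and $\tilde g(t_j)=\varphi_j^*g(t_j)$. Let $\psi_t$ be the flow of $-V-W(\tilde g)$ with $\psi_{t_j}=\mathrm{id}$. This vector field has length $o(s_j^{-1/2})$, so $\psi_t$ moves points by $o(\sqrt{s_j})$. Therefore $\hat g(t)=\psi_t^*\tilde g(t)$ is a Ricci flow on $B(\frac74R_j)$. It starts at $\varphi_j^*g(t_j)$ and satisfies $|\Rm|\leq C(n)/s$.

We rescale by $s_j^{-1}$ and apply Lemma~\ref{LEM:local} about the points of $\varphi_j(B(\frac32R_j))$, with $\ell=R_j/(8\sqrt{s_j})$. Its hypotheses hold by (P2) and because $\tilde g$ is close to $g_c$. Note that $e^{-c\ell}$ is smaller than any power of $s_j$. Define
$$
\phi_t=\varphi_j\circ\psi_t^{-1}\colon B(R_j)\to S^n .
$$
For all $t\in[t_j,t_{j+1}]$ at which $g$ exists, we obtain
\begin{equation}\label{EQ:compare}
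|\phi_t^*g(t)-g_1-f|_{C^2}\leq s_j^{d}\qquad\text{on }B(R_j).
\end{equation}
At $t=t_{j+1}$ the same bound holds in $C^3$. Moreover, $|\Rm(g)|\leq C(n)/s$ on $\varphi_j(B(\frac32R_j))$. Once we know that $g$ exists at time $t_{j+1}$, we let $\varphi_{j+1}$ be the restriction of $\phi_{t_{j+1}}$ to $B(4R_{j+1})\subset B(R_j)$. Shi's interior estimates then give (P2) for $j+1$, with constants depending only on $n$ and $i$.

\emph{Step 3: positivity.} By \eqref{EQ:omega}, \eqref{EQ:auxestimate} and \eqref{EQ:compare}, we have $|\phi_t^*g(t)-g_0|_{C^2}=o(\mu)$ on $B(2r_j)$. Proposition~\ref{PROP:curvature} shows that $g(t)$ has $\sec>0$ on $\phi_t(B(2r_j))$. Since $(d-2)\gamma_1<1$, it also shows that the curvature operator is positive on
$$
Z_t=\phi_t\big(B(2r_j)\setminus B(r_{j+1}/2)\big).
$$

The compact set $M_j=S^n\setminus\varphi_j(B(r_j))$ does not depend on $t$. Its boundary lies in $Z_t$, and its complement lies in $\phi_t(B(2r_j))$. Together with (P3), this says that the curvature operator is positive on the parabolic boundary of $M_j$. As long as the curvature operator is non-negative on $M_j$, so is the reaction term in its evolution equation \cite{Ham86}. Its least eigenvalue is then a supersolution of the heat equation in the barrier sense. By the minimum principle, there is no first time at which this eigenvalue vanishes on $M_j$.

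Thus the curvature operator stays positive on $M_j\cup Z_t$, and $\sec>0$ on all of $S^n$. At time $t_{j+1}$ this gives (P3) for $j+1$.

\emph{Step 4: existence.} Suppose that $g$ becomes singular at a time $t_*\leq t_{j+1}$. Outside $M_j$ the curvature stays bounded, by Step 2. So on $[t_j,t_*)$ the curvature operator is bounded below and the volume is bounded away from zero. As $\Ric>0$, the diameter does not increase. By Bishop--Gromov, all balls of radius $r\leq\diam g(t_j)$ have volume at least $v_0r^n$, with $v_0>0$ independent of $t$.

We rescale at points and times where $|\Rm|$ attains its maximum up to that time and tends to infinity. By Hamilton's compactness theorem we obtain a complete non-flat ancient flow with bounded non-negative curvature operator. In it, every ball of radius $r$ has volume at least $v_0r^n$. But Perelman proved that a non-collapsed ancient flow of this kind has asymptotic volume ratio zero \cite[Proposition~11.4]{Pe02}. This is a contradiction.

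\emph{Step 5: the new error.} By \eqref{EQ:auxestimate}, \eqref{EQ:compare} and \eqref{EQ:tail},
$$
\|f_{j+1}-\cA z_j-\chi_{j+1}\cA(f_j-z_j)\|=o(1).
$$
Multiplication by $\chi_{j+1}$ has norm at most $2$. Hence $\|\chi_{j+1}\cA(f_j-z_j)\|\leq\frac12$, by Lemma~\ref{LEM:linear}. The projection of this term to $\cU$ is $o(1)$, because $\pi\cA(f_j-z_j)=0$ and $\chi_{j+1}=1$ on a ball whose radius in $y$ tends to infinity. This proves \eqref{EQ:recursion}, and (P1) for $j+1$.

Finally, the Ricci flow on $S^n$, the solution of \eqref{EQ:aux} and the maps $\psi_t$ depend continuously on their data in the smooth topology. This gives the last assertion.
\end{proof}

\subsection{Choosing the parameter}

\begin{proposition}\label{PROP:shoot}
There is a parameter $z$ for which $z_j$ is defined and $|z_j|\leq1$ for all $j$.
\end{proposition}

\begin{proof}
Let $E_j$ be the set of parameters with $|z_i|\leq1$ for all $i\leq j$, and let $O_j=\{z\in E_j:|z_j|<1\}$. By induction and Proposition~\ref{PROP:step}, $E_j$ is compact, and $z_{j+1}$ is defined and continuous on it. On $E_{j+1}$, inequality \eqref{EQ:recursion} gives $2|z_j|\leq|\cA z_j|\leq\frac32$. So $E_{j+1}\subset O_j$. Also $E_0\subset\{|z|<2\}$. It follows inductively that each $O_j$ is open in $\cU$, and that $|z_j|=1$ on $\partial O_j$.

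We claim that the Brouwer degree $\deg(z_j,O_j,0)$ equals $1$. For $j=0$ this holds because $|z_0-z|=o(1)$. On $\partial O_j$ we have $|\cA z_j|\geq2>|z_{j+1}-\cA z_j|$, and $\cA$ has positive determinant on $\cU$. Hence $\deg(z_{j+1},O_j,0)=\deg(z_j,O_j,0)$. All zeros of $z_{j+1}$ lie in $O_{j+1}$, so the claim follows by excision.

Thus the nested compact sets $E_j$ are non-empty, and we take $z$ in their intersection.
\end{proof}

\section{Diameter and blow-up rate}\label{S:proofs}

We can now prove the general statement behind Theorems~\ref{THM:A} and~\ref{THM:B}.

\begin{theorem}\label{THM:general}
The conclusions of Theorem~\ref{THM:A} hold whenever $n=m+k$ with $2\leq m<\RH(k)$.
\end{theorem}

\begin{proof}
After increasing $q$, we may assume that $q=2-\frac2{d-1}$ for an even $d\geq6$. Let $g$ be the flow with the parameter from Proposition~\ref{PROP:shoot}. By Proposition~\ref{PROP:step}, it exists and has $\sec>0$ on $[t_0,0)$. In particular, its distances do not increase. By (P1), \eqref{EQ:omega} and Proposition~\ref{PROP:approx},
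\begin{equation}\label{EQ:final}
|\varphi_j^*g(t_j)-g_0(t_j)|_{C^2}=o(\sqrt{s_j})\qquad\text{on }B(2R_j),\text{ as }j\to\infty .
\end{equation}
So the curvature is unbounded, and $0$ is the singular time. As for every singular flow, it follows that $\max|\Rm|\geq c/s$. Also $\diam g(t_j)\geq R_j$ by \eqref{EQ:final}, and hence
\begin{equation}\label{EQ:lowerdiam}
\diam g(t)\geq cs^\gamma .
\end{equation}
Since $\gamma<\frac12$, we get $(\diam g(t))^2\max|\Rm|\to\infty$.

We claim that $\diam g(t)\to0$. Let $\Sigma=\{|x|=R_j\}$, with outer unit normal $\mathsf n$. For the metric $g_0(t_j)$ and a vertical unit vector $v$,
$$
\langle\nabla_v\mathsf n,v\rangle=\mathsf n(\log u)=-\frac{\varepsilon\,\mathsf n(P)}{2s_jN}\leq-2\kappa_j,\qquad\kappa_j=\frac{\varepsilon R_j^{d-1}}{s_j}.
$$
Here $\kappa_j\to\infty$, because $(d-1)\gamma<1$. By \eqref{EQ:final}, passing to $\varphi_j^*g(t_j)$ changes the second fundamental form of $\Sigma$ by $o(1)$. So for large $j$, every point of $\varphi_j(\Sigma)$ has a unit tangent vector $v$ with $\langle\nabla_v\mathsf n,v\rangle\leq-\kappa_j$.

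Consider a shortest geodesic, of length $\ell>0$, from $\varphi_j(\Sigma)$ to a point outside $\varphi_j(B(R_j))$. It starts in the direction $\mathsf n$. Transport $v$ in parallel along it, and multiply by the affine function which decreases from $1$ to $0$. Since $\sec>0$, the second variation formula gives $0\leq1/\ell-\kappa_j$. Consequently $\diam g(t_j)\leq CR_j+2/\kappa_j\to0$, which proves the claim.

Finally, suppose that $|\Rm|\leq Cs^{-q}$. By the distance distortion estimate \cite[Lemma~8.3(b)]{Pe02}, a bound $|\Rm|\leq K$ at a given time implies that distances decrease at a rate of at most $C(n)\sqrt K$. Integrating from $t$ to $0$ and using the claim, we find
$$
\diam g(t)\leq Cs^{1-q/2}=Cs^{1/(d-1)} .
$$
This contradicts \eqref{EQ:lowerdiam}, since $\gamma<\frac1{d-1}$. A translation in time completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:A}]
If $n\geq6$ and $n\equiv2,3\pmod4$, write $n=m+k$ with $m\in\{2,3\}$ and $4\mid k$. Then $\RH(k)\geq4$. If $n\geq6$ and $n\equiv4,5\pmod8$, write $n=m+k$ with $m\in\{4,5\}$ and $8\mid k$. Then $\RH(k)\geq8$. In both cases $k>0$, and Theorem~\ref{THM:general} applies.
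\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:B}]
For $n=6,7$ use Theorem~\ref{THM:A}. For $n\geq8$, take the product of the flow on $S^6$ with a round shrinking $S^{n-6}$ whose extinction time is greater than $T$.
\end{proof}

\begin{remark}
Dimension $24$ is covered by $m=8$ and $k=16$. The first dimensions $n\geq4$ which Theorem~\ref{THM:general} misses are $4,5,8,9$, and we do not know whether such flows exist there. We have also proved only a lower bound for the blow-up rate. By analogy with \cite{AIK15}, we expect the exact rate of our examples to be $(T-t)^{-2+2/d}$.
\end{remark}

\end{document}
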